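\documentclass[a4paper,12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\bq}{/\!\!/}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{center}
\textbf{Polynomial deformations of the round products $S^2\times S^2$ and $S^2\times S^3$ to positive curvature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that every product of round metrics on $S^2\times S^2$ or $S^2\times S^3$ is the initial point of an explicit polynomial path of metrics of positive sectional curvature. This answers the question of whether the round product on $S^2\times S^2$ has a real-analytic positively curved deformation.
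\end{abstract}

\section{Introduction}

Non-negatively curved manifolds are plentiful, while positively curved ones are scarce. A basic problem is to decide when a metric of the first kind can be improved to one of the second. For many years the available constructions stopped part of the way, at quasi-positive or almost positive curvature. Examples include the sphere of Gromoll and Meyer \cite{GM}, the manifolds of Wilking \cite{Wi}, and the biquotients $Sp(3)\bq Sp(1)^2$ of DeVito, DeYeso, Ruddy, and Wesner \cite{DDRW}.

The classical test case is a Riemannian product. Bourguignon, Deschamps, and Sentenac \cite{BDS} studied whether a product metric can be the initial point of an analytic path of positively curved metrics. They showed that this is impossible in the absence of Killing fields, which leaves open the product of round spheres.

In 2026, Brendle and Hung \cite{BH} disproved the Hopf conjecture by finding a positively curved metric on $S^2\times S^2$. Guo, Fang, and Lu \cite{GFL} then found one on $S^2\times S^3$. Further constructions appear in \cite{CGS,LP,Ot,SV}. These metrics are perturbations of Cheeger-type metrics rather than of the product itself. Burago and Qiu \cite{BQ} obtained a \emph{sequence} of positively curved metrics converging smoothly to the unit round product on $S^2\times S^2$, and they record the existence of a real-analytic deformation as an open problem. We prove the following.

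\begin{theorem}\label{main}
Let $(M,g)$ be the Riemannian product of a round $S^2$ with a round $S^2$ or $S^3$, of arbitrary radii. There are smooth symmetric tensors $h_1,\dots,h_{12}$ on $M$ and a constant $c>0$ such that
$$g+th_1+\dots+t^{12}h_{12}$$
has sectional curvature at least $c\,t^{12}$ for all sufficiently small $t>0$.
\end{theorem}

More precisely, rescale so that $M=B\times F$, where $B\subseteq\R^3$ is the unit sphere. Write $y$ for the point of $B$. Let $G=Sp(1)$, with Lie algebra $(\R^3,\times)$, act on $B$ by rotations. Let it act on $F=S^2$ by rotations and on $F=S^3$ by left multiplication. For $v\in\R^3$, let $v_B=v\times y$ and $v_F$ be the action fields. A covector $\xi\in T^*M$ has momenta $m,\nu,\mu\in \R^3$, defined by
$$\ip{m(\xi)}{v}=\xi(v_B),\qquad \ip{\nu(\xi)}{v}=\xi(v_F),\qquad \mu=m+\nu .$$
The product metric induces the quadratic form $g^*=|m|^2+\lambda|\nu|^2$ on $T^*M$, where $\lambda>0$ depends on the radius of $F$. We define $g_t$ by its dual form
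\begin{equation}\label{metric}
\begin{split}
g_t^*=g^*&+t|\mu|^2+t^2(\mu_3^2-\mu_1^2)\\
&+2t^6\ip{y}{\nu}(m_1+m_2+m_3)+\tfrac1{20}t^8(4m_1m_3-m_2^2).
\end{split}
\end{equation}
We will show that $\sec_{g_t}\geq c\,t^{12}$. The path in Theorem \ref{main} is the Taylor polynomial of $g_t$ of degree $12$.

The terms of order $t$ and $t^2$ form a Cheeger deformation with respect to a left invariant metric on $G$. The remaining flat surfaces carry a unit vector $n$ which moves according to Euler's equations for a rigid body. The term of order $t^6$ makes the curvature positive except where $n$ lies on one great circle. The motion does not preserve this circle, which allows the term of order $t^8$ to make the curvature positive there too.

By way of comparison, the idea of perturbing the metrics of Cheeger \cite{Ch} and M\"uter \cite{Mu} to second order, and redistributing the resulting curvature along their flats by a further first variation, is that of \cite{BH}. An anisotropic modification of the Cheeger metric also enters the explicit example in \cite{SV}. What is new here is that the perturbation stays under control, at polynomial rates, as the Cheeger parameter tends to $0$. This comes from a cancellation in Lemma \ref{mixed}. The proof uses no computer calculation.

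Theorem \ref{main} does not produce a new simply connected manifold of positive curvature, although it does produce the quotients in Corollary \ref{quot}. We have not been able to extend the argument to higher dimensional products or to the biquotients of \cite{DDRW}.

The paper is organized as follows. Section 2 collects the curvature formulas we need. Section 3 classifies the $0$ curvature planes of the Cheeger deformation, see Theorem \ref{class}. Section 4 estimates the last two terms of \eqref{metric} and proves Theorem \ref{main}. Section 5 discusses the symmetries and quotients of the metrics.

\section{Preliminaries}

We specify metrics by their \emph{cometrics}, that is, by the dual quadratic forms on the cotangent bundle. For covectors $\alpha,\beta$ with dual vectors $\alpha^\sharp,\beta^\sharp$, we write
$$\kappa(\alpha,\beta)=R(\alpha^\sharp,\beta^\sharp,\beta^\sharp,\alpha^\sharp)$$
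for the unnormalized sectional curvature. When the metric varies, the covectors are held fixed.

\subsection{Curvature in terms of the cometric}

The following formula is due to Micheli, Michor, and Mumford \cite{MMM}. We only need a special case.

\begin{proposition}\label{formula}
Suppose $\alpha$ and $\beta$ are closed $1$-forms of constant length, and set $A=\alpha^\sharp$, $A'=\beta^\sharp$, and $f=\ip{\alpha}{\beta}$. Then
$$\kappa(\alpha,\beta)=-\tfrac12(AA'+A'A)f+\tfrac14|df|^2-\tfrac34\big|[A,A']\big|^2.$$
\end{proposition}

\begin{proof}
Since $\nabla A$ and $\nabla A'$ are symmetric, we have $\nabla_AA=\nabla_{A'}A'=0$ and
$$2\nabla_AA'=\nabla f+[A,A'],\qquad 2\nabla_{A'}A=\nabla f-[A,A'].$$
Also $\ip{\nabla_AA'}{A}=Af$. Hence
$$\kappa=-A'Af+\ip{\nabla_AA'}{\nabla_{A'}A}-\ip{[A,A']}{\nabla_AA'},$$
and substitution gives the result.
\end{proof}

\subsection{The geometry of Riemannian submersions}\label{subm}

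A submersion $\pi$ is Riemannian exactly when $\pi^*$ preserves the length of covectors. In that case O'Neill's formula \cite{On} gives $\kappa(\alpha,\beta)\geq\kappa(\pi^*\alpha,\pi^*\beta)$, and horizontal geodesics project to geodesics.

Suppose in addition that the fibers are totally geodesic. Let $X,X'$ be horizontal, let $Y,Y'$ be vertical, and let $\mathcal A_XX'=\frac12[X,X']^{\mathrm{vert}}$ be the O'Neill tensor. Then \cite[Theorem 9.28]{Be}
\begin{equation}\label{oneill}
R(Y',Y,Y,X)=0,\qquad R(X,X',Y,X)=\pm\ip{(\nabla_X\mathcal A)_XX'}{Y}.
\end{equation}
The sign will play no role.

\subsection{Variations along flats}

By a \emph{flat} we mean a totally geodesic immersion of the $(u,v)$-plane for which the induced metric has constant coefficients.

\begin{proposition}\label{variation}
Suppose $g$ is non-negatively curved, and let $\alpha,\beta$ be the covectors dual to $\partial_u,\partial_v$ along a flat. If the cometric is varied to $g^*+sP$, then
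$$\frac{d}{ds}\Big|_{s=0}\kappa(\alpha,\beta)=\tfrac12\partial_v^2P(\alpha,\alpha)+\tfrac12\partial_u^2P(\beta,\beta)-\partial_u\partial_vP(\alpha,\beta).$$
\end{proposition}

\begin{proof}
The pair $(\partial_u,\partial_v)$ minimizes the unnormalized curvature of $g$. So the dependence of $\alpha^\sharp$ and $\beta^\sharp$ on $s$ contributes nothing to first order. The second fundamental form of the flat is $O(s)$, so by the Gauss equation we need only differentiate its intrinsic curvature. If the induced metric has first variation $h$, that derivative is
$$\partial_u\partial_vh_{uv}-\tfrac12\partial_v^2h_{uu}-\tfrac12\partial_u^2h_{vv}.$$
Finally, $h_{uu}=-P(\alpha,\alpha)$, $h_{uv}=-P(\alpha,\beta)$, and $h_{vv}=-P(\beta,\beta)$.
\end{proof}

\section{Classification of the $0$ curvature planes}

Let $D=\diag(-1,0,1)$ and $\Phi=I+tD$. In this section we study the metric $\bar g_t$ with cometric
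$$\bar g_t^{\,*}=g^*+t\ip{\Phi\mu}{\mu},$$
which is the first line of \eqref{metric}. Throughout, $t>0$ is small, and $c$ and $C$ denote positive constants which do not depend on $t$ or on the plane.

Give $G$ the left invariant metric with cometric $t\Phi$, and consider
$$\pi:M\times G\to M,\qquad \pi(p,\gamma)=\gamma^{-1}p.$$
Its fibers are the orbits of the isometric diagonal left action of $G$. At $(p,1)$ we have $\pi^*\xi=(\xi,-\mu(\xi))$. Thus $\pi$ is a Riemannian submersion onto $(M,\bar g_t)$. This is Cheeger's construction \cite{Ch}.

Let $\cG$ be the compact manifold of $2$-planes in $T^*M$, equipped with any Riemannian metric. We regard $\kappa$ as a function on $\cG$ by evaluating it on bases which are orthonormal for the fixed cometric $|m|^2+|\nu|^2$.

Let $\cM\subseteq\cG$ be the submanifold of \emph{mixed planes}, those spanned by some $\alpha\in T^*B$ and $\beta\in T^*F$. For such a plane we always normalize so that $|m(\alpha)|=|\nu(\beta)|=1$. Let
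$$\cZ=\{\alpha\wedge\beta\in\cM: m(\alpha)=\pm\nu(\beta)\}.$$
On $\cZ$ we choose the sign of $\beta$ so that $m(\alpha)=\nu(\beta)$, and we call this unit vector $n$. It is determined up to sign and is orthogonal to $y$.

The map from the projectivized cotangent bundle of $B$ to $\R P^2$ given by $[\alpha]\mapsto[m(\alpha)]$ is equivariant, and hence is a submersion. It follows that $\cZ$ is a compact submanifold of $\cM$, and that on $\cM$ the function $|m(\alpha)\times\nu(\beta)|$ is comparable to the distance to $\cZ$. For $\sigma\in\cG$, set
$$a=\operatorname{dist}(\sigma,\cM),\qquad d=\operatorname{dist}(\sigma,\cZ).$$

\begin{theorem}\label{class}
The curvature $\bar\kappa$ of $\bar g_t$ satisfies
$$\bar\kappa\geq c\,(a^2+t^3d^2).$$
Every plane $\alpha\wedge\beta\in\cZ$ is tangent to a flat, with $\alpha,\beta$ dual to $\partial_u,\partial_v$ at the origin. Along this flat, the covectors dual to $\partial_u$ and $\partial_v$ have momenta $(m,\nu)=(N,0)$ and $(0,N)$ respectively, where $N=N(u+v)$ solves
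\begin{equation}\label{euler}
N'=-t^2\,N\times DN,\qquad N(0)=n.
\end{equation}
In particular, $\cZ$ is precisely the set of $0$ curvature planes of $\bar g_t$.
\end{theorem}

\begin{proof}
For a plane with basis $\xi,\zeta$, put
$$E_1=|m(\xi)\times m(\zeta)|^2+|\nu(\xi)\times\nu(\zeta)|^2,\qquad E_2=|\mu(\xi)\times\mu(\zeta)|^2.$$
For small $t$, the cometric $\Phi$ is close to the round one on $G$, so its curvature has a uniform positive lower bound. Multiplying a cometric by $t$ multiplies $\kappa$ by $t^3$. Therefore O'Neill's formula gives
$$\bar\kappa\geq c\,(E_1+t^3E_2).$$

If $E_1=0$, then the plane projects with rank at most one to both $T^*B$ and $T^*F$, so it is mixed. A tubular neighborhood of $\cM$ is parametrized by the planes
\begin{equation}\label{tube}
(\alpha+\beta')\wedge(\beta+\alpha'),
\end{equation}
where $\alpha'\in T^*B$ is orthogonal to $\alpha$ and $\beta'\in T^*F$ is orthogonal to $\beta$. On these planes, $E_1$ is comparable to $|\alpha'|^2+|\beta'|^2$, while
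$$\sqrt{E_2}=|m(\alpha)\times\nu(\beta)|+O(|\alpha'|+|\beta'|).$$
By compactness, $E_1\geq ca^2$ and $E_1+E_2\geq cd^2$ on all of $\cG$. This proves the inequality.

Now let $\alpha\wedge\beta\in\cZ$. Let $\gamma_1,\gamma_2,\gamma_3$ be the geodesics of $B$, $F$, and $G$ with initial covectors $\alpha$, $\beta$, and $-n$, where $\gamma_3(0)=1$. The map
$$(u,v)\mapsto\big(\gamma_1(u),\gamma_2(v),\gamma_3(u+v)\big)$$
is a flat in $M\times G$. Momentum is conserved along each of the three geodesics, so both coordinate fields have total momentum $n-n=0$ everywhere. The flat is therefore horizontal, and it projects to a flat in $(M,\bar g_t)$.

The projection applies $\gamma_3(u+v)^{-1}$ to the first two factors. So the momenta are as stated, with $N=\operatorname{Ad}_{\gamma_3^{-1}}n$. Since $\gamma_3^{-1}\gamma_3'=-t\Phi N$, we get $N'=t\,\Phi N\times N$, which is \eqref{euler}.
\end{proof}

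\section{New metrics with positive curvature}

Set $e=(1,1,1)$, and define
$$\chi(v)=4v_1v_3-v_2^2,\qquad H=2\ip{y}{\nu}\ip{e}{m},\qquad K=\chi(m).$$
The form $\bar g_t^{\,*}+sH+rK$ is polynomial in $(t,s,r)$ and is positive definite near $(0,0,0)$. Its curvature is a smooth function of $(t,s,r,\sigma)$, including at $t=0$. Taylor's theorem gives, uniformly in $t$ and $\sigma$,
\begin{equation}\label{taylor}
\kappa=\bar\kappa+s\,\kappa_H+r\,\kappa_K+s^2\kappa_{HH}+O(|s|^3+|sr|+r^2).
\end{equation}
The coefficients are smooth functions of $(t,\sigma)$. The metric \eqref{metric} is the case $s=t^6$, $r=t^8/20$.

We first study the coefficients along $\cZ$, and then in the directions transverse to it.

\subsection{The first variations along $\cZ$}

Let a dot denote differentiation along the vector field $n\times Dn$, so that
$$\dot n_1=n_2n_3,\qquad \dot n_2=-2n_1n_3,\qquad \dot n_3=n_1n_2.$$

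\begin{lemma}\label{first}
On $\cZ$ we have $\kappa_H=0$ and $\kappa_K=\frac12t^4\ddot\chi(n)$.
\end{lemma}

\begin{proof}
Apply Proposition \ref{variation} to the flat in Theorem \ref{class}. At each point of this flat, $N$ is a value of $m$, so it is orthogonal to $y$. Hence $\ip{y}{\nu}$ vanishes on both coordinate covectors, and $H$ vanishes on their span. This gives $\kappa_H=0$.

For $K$, the only non-zero entry is $K(\alpha,\alpha)=\chi(N(u+v))$. By \eqref{euler}, its second derivative in $v$ at the origin is $t^4\ddot\chi(n)$.
\end{proof}

\begin{lemma}\label{sphere}
For every unit vector $n\in\R^3$,
$$\Theta(n):=\tfrac14\ip{e}{n}^2+\tfrac1{40}\ddot\chi(n)>0.$$
\end{lemma}

\begin{proof}
Differentiating twice, we find
\begin{align*}
(n_1n_3)\,\ddot{}&=-2n_1n_3(n_1^2+n_3^2)+4n_1n_2^2n_3,\\
(n_2^2)\,\ddot{}&=8n_1^2n_3^2-4n_2^2(n_1^2+n_3^2).
\end{align*}
Put $\varepsilon=\ip{e}{n}$ and $\rho=(8n_1^2n_3^2+4n_2^4)^{1/2}$. Since $(n_1+n_3)^2-n_2^2=\varepsilon(n_1-n_2+n_3)$, we obtain
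$$\ddot\chi=\rho^2+\varepsilon\,(n_1-n_2+n_3)(4n_2^2-8n_1n_3).$$
By the Cauchy--Schwarz inequality, $|n_1-n_2+n_3|\leq\sqrt3$ and $|4n_2^2-8n_1n_3|\leq\sqrt{12}\,\rho$. Therefore
$$40\,\Theta\geq10\varepsilon^2+\rho^2-6|\varepsilon|\rho=\varepsilon^2+(\rho-3|\varepsilon|)^2.$$
The right side vanishes only if $\varepsilon=\rho=0$. In that case $n_2=n_1n_3=n_1+n_3=0$, so $n=0$.
\end{proof}

\subsection{The variations transverse to $\cZ$}

In the directions tangent to $\cM$, the Hessian of $\bar\kappa$ is only bounded below by a multiple of $t^3$. A gradient of $\kappa_H$ of size $t$ in these directions could therefore cost $s^2/t$, which would outweigh any gain of order $s^2$. The next lemma shows that there is no such gradient.

For a mixed plane $\alpha\wedge\beta$, let $X\in T_yB\subseteq\R^3$ be the unit vector dual to $\alpha$ in the round metric, and abbreviate $m=m(\alpha)$ and $\nu=\nu(\beta)$. Then $m=y\times X$, so $y,X,m$ is an oriented orthonormal frame of $\R^3$. We denote the components of a vector $v$ in this frame by $v_y,v_X,v_m$. The plane lies in $\cZ$ if and only if $\nu_y=\nu_X=0$.

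\begin{lemma}\label{mixed}
On $\cM$ we have
$$\kappa_H=t\,\nu_X(\nu_ye_X-\nu_Xe_y)+O(t^2),$$
where the remainder is $t^2$ times a smooth function. On $\cZ$ we have
$$\kappa_{HH}=\tfrac14\ip{e}{n}^2+O(t).$$
\end{lemma}

\begin{proof}
The term $t^2\ip{D\mu}{\mu}$ does not affect the coefficients in question. So it suffices to expand the curvature of $g^*+t|\mu|^2+sH$ to second order in $(t,s)$. We write $O_j$ for terms of total order at least $j$ in $(t,s)$. Gradients, norms, and covariant derivatives below refer to $g$.

Extend $\alpha$ locally to the differential of the signed distance, in $B$, from the great circle through $y$ orthogonal to $X$. Extend $\beta$ in the same way, up to a constant factor, using a great hypersphere of $F$. Let $X$ and $Y$ be the dual vector fields for $g$. These fields commute, their integral curves are geodesics, and $\nabla X=\nabla Y=0$ at the given point. Moreover, $m$ is a function on $B$ and $\nu$ is a function on $F$, with
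$$|m|=|\nu|=1,\qquad Xm=0,\qquad Y\nu=0.$$

In the varied metric, $\alpha$ and $\beta$ have constant length, and their inner product is
$$f=t\,\nu_m+s\,\nu_ye_m.$$
Their dual vector fields are $(1+t)X+W$ and $(1+t/\lambda)Y+U$, where
$$W=(t\,m+s\,e_my)_F,\qquad U=(t\,\nu+s\,\nu_ye)_B.$$
Note that $f=\beta(W)=\alpha(U)$ and $Yf=0$. Proposition \ref{formula} now gives
\begin{equation}\label{expand}
\begin{split}
\kappa={}&-\tfrac12YWf+\tfrac14|\nabla^Ff|^2-\tfrac34\big|[Y,W]\big|^2\\
&-\tfrac12(XU+UX)f+\tfrac14|\nabla^Bf|^2-\tfrac34\big|[X,U]\big|^2+O_3.
\end{split}
\end{equation}

On each copy of $F$, the field $W$ is Killing. So at the given point we have $[Y,W]=\nabla_YW$ and $\nabla^Ff=-\nabla_YW$. Since $Yf=0$, it follows that $YWf=[Y,W]f=-|\nabla_YW|^2$. The first line of \eqref{expand} is therefore
$$\left(\tfrac12+\tfrac14-\tfrac34\right)|\nabla_YW|^2=0.$$

For the second line, put $P=[X,U]=\nabla_XU$ and $Q=\nabla^Bf$ at the given point. Then $XUf=UXf+\ip{P}{Q}$, so
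\begin{equation}\label{short}
\kappa=-UXf+\tfrac14\ip{Q+P}{Q-3P}+O_3.
\end{equation}
The derivative of the frame $(y,X,m)$ in the direction $X$ is $(X,-y,0)$ everywhere. Its derivative in the direction $m$ at the given point is $(m,0,-y)$. Using $v_B=v_mX-v_Xm$, we find
$$U=fX-(t\nu_X+s\nu_ye_X)\,m,\qquad Xf=s\,\nu_Xe_m.$$
At the given point, this yields
\begin{align*}
P&=s\nu_Xe_m\,X+(t\nu_y-s\nu_Xe_X+s\nu_ye_y)\,m,\\
Q&=s\nu_Xe_m\,X+(-t\nu_y+s\nu_me_m-s\nu_ye_y)\,m,\\
UXf&=-sf\nu_ye_m+s(t\nu_X+s\nu_ye_X)\nu_Xe_y.
\end{align*}

Substitute these into \eqref{short}. There is no linear term, and the coefficient of $ts$ is
$$\nu_m\nu_ye_m-\nu_X^2e_y-\nu_y(\nu_me_m-\nu_Xe_X)=\nu_X(\nu_ye_X-\nu_Xe_y).$$
On $\cZ$ we have $P=0$, $UXf=0$, and $Q=s\ip{e}{n}m$. So the coefficient of $s^2$ there is $\frac14\ip{e}{n}^2$.
\end{proof}

It remains to consider the directions normal to $\cM$.

\begin{lemma}\label{normal}
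At $t=0$, the differential of $\kappa_H$ vanishes at every point of $\cZ$.
\end{lemma}

\begin{proof}
By Lemma \ref{mixed}, $\kappa_H$ vanishes on $\cM$ when $t=0$. So we need only differentiate in the directions $\alpha',\beta'$ of \eqref{tube}.

Define an $\R^3$-valued $1$-form on $B$ by $\omega(Z)=\ip{e_B}{Z}\,y$. Consider the connection metric on $B\times F\to B$ with the given metrics on base and fiber, for which the horizontal lift of $Z$ is $Z+s\,\omega(Z)_F$. Its fibers are totally geodesic, and its cometric is
$$g^*+sH+s^2\ip{y}{\nu}^2|e_B|^2.$$
We may therefore use it to compute $\kappa_H$.

Let $\alpha\wedge\beta\in\cZ$. In the connection metric, $\alpha^\sharp$ and $\alpha'^\sharp$ are horizontal. Since $\ip{y}{n}=0$, the vector $\beta^\sharp$ is vertical. The derivative of $\kappa$ in the direction $(\alpha',\beta')$ is
$$2R(\beta'^\sharp,\beta^\sharp,\beta^\sharp,\alpha^\sharp)+2R(\alpha^\sharp,\alpha'^\sharp,\beta^\sharp,\alpha^\sharp).$$
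We must show that this is $O(s^2)$.

In the first term, the vertical part of $\beta'^\sharp$ contributes nothing, by \eqref{oneill}. Its horizontal part is $O(s)$. This part is paired with a component of $R$ which vanishes for the product metric, and so is also $O(s)$. Thus the first term is $O(s^2)$.

For the second term, note that the O'Neill tensor is $\frac s2(d\omega)_F+O(s^2)$, and that $\alpha'$ is dual to a multiple of $n\in T_yB$. By \eqref{oneill}, the second term is a multiple of
$$s\,(\nabla_Xd\omega_n)(X,n)+O(s^2),\qquad \omega_n=\ip{\omega}{n}=\ip{y}{n}\ip{e_B}{\cdot\,}.$$
The geodesic of $B$ tangent to $X$ is the great circle $\ip{y}{n}=0$. Along it, both $X$ and $n$ are parallel, and
$$d\omega_n(X,n)=-\ip{e_B}{X}=-\ip{e}{n}$$
is constant. Hence $(\nabla_Xd\omega_n)(X,n)=0$.
\end{proof}

\begin{corollary}\label{bound}
On all of $\cG$, we have $|\kappa_H|\leq C(ta+t^2d+d^2)$.
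\end{corollary}

\begin{proof}
The claim is clear outside a fixed neighborhood of $\cZ$. Cover $\cZ$ by finitely many charts $(z,p,q)$ in which $\cM=\{q=0\}$ and $\cZ=\{p=q=0\}$. In each chart, $|q|\leq Ca$ and $|p|\leq Cd$.

Along $\cZ$ we have $\kappa_H=0$ by Lemma \ref{first}, and $\partial_q\kappa_H=O(t)$ by Lemma \ref{normal}. The coefficient of $t$ in Lemma \ref{mixed} is quadratic in $(\nu_y,\nu_X)$, so it vanishes to second order on $\cZ$. Thus $\partial_p\kappa_H=O(t^2)$ along $\cZ$. Taylor's theorem in $(p,q)$ finishes the proof.
\end{proof}

\subsection{Positive curvature on $S^2\times S^2$ and $S^2\times S^3$}

We can now prove that the metrics \eqref{metric} are positively curved.

\begin{theorem}\label{positive}
There is a $c>0$ such that $\sec_{g_t}\geq c\,t^{12}$ for all sufficiently small $t>0$.
\end{theorem}

\begin{proof}
Put $s=t^6$ and $r=t^8/20$ in \eqref{taylor}. The remainder there is $O(t^{14})$.

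Given $\sigma\in\cG$, choose a nearest point of $\cZ$, and let $n$ be its unit vector. The functions $\kappa_K$ and $\kappa_{HH}$ are Lipschitz, uniformly in $t$. So Lemmas \ref{first} and \ref{mixed} give
$$r\,\kappa_K+s^2\kappa_{HH}\geq t^{12}\,\Theta(n)-Ct^8d-Ct^{13}.$$
Combining this with Theorem \ref{class} and Corollary \ref{bound}, we obtain
$$\kappa\geq c\,(a^2+t^3d^2)-C(t^7a+t^8d+t^6d^2)+t^{12}\,\Theta(n)-Ct^{13}.$$

For small $t$, the negative terms involving $a$ and $d$ satisfy
$$Ct^7a\leq ca^2+C't^{14},\qquad Ct^8d\leq\tfrac c2t^3d^2+C't^{13},\qquad Ct^6d^2\leq\tfrac c2t^3d^2,$$
for a suitable constant $C'$. Therefore
$$\kappa\geq t^{12}\min\Theta-O(t^{13}),$$
and $\min\Theta>0$ by Lemma \ref{sphere}. The areas used to normalize $\kappa$ are uniformly bounded, so the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The metric $g_t$ is the inverse of a polynomial in $t$, so it is real-analytic in $t$ near $0$, and $g_0=g$. It differs from its Taylor polynomial of degree $12$ by $O(t^{13})$ in the $C^2$ norm. Their sectional curvatures therefore differ by $O(t^{13})$, and Theorem \ref{positive} applies.
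\end{proof}

\section{The symmetries and topology of the examples}

The cometric \eqref{metric} depends only on $y$, $m$, and $\nu$. These are preserved by every isometry of $F$ which commutes with $G$. Such isometries include the antipodal map of $S^2$ and the right multiplications of $S^3$. They preserve $g_t$ and its Taylor polynomial, so Theorem \ref{main} passes to the corresponding quotients.

\begin{corollary}\label{quot}
The conclusion of Theorem \ref{main} holds for the locally symmetric metrics on $S^2\times\R P^2$ and on $S^2\times (S^3/\Gamma)$, for every finite subgroup $\Gamma\subseteq Sp(1)$. In particular, every finite subgroup of $Sp(1)$ is the fundamental group of a closed positively curved $5$-manifold.
\end{corollary}

Suppose $\Gamma$ contains the quaternion group $Q_8$, as the binary tetrahedral, octahedral, and icosahedral groups do. A real representation of $Q_8$ which acts freely on the unit sphere has dimension divisible by $4$. Hence $\Gamma$ is not the fundamental group of any $5$-dimensional spherical space form. Since $\Gamma$ is not cyclic, it also differs from the fundamental groups of the circle bundles in \cite{Ot}.

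Finally, a covector pulled back from $B$ has $\nu=0$, so its $g_t$-length depends only on $m$. Thus the projection $(M,g_t)\to B$ is a Riemannian submersion onto a metric close to the round one. For $F=S^2$, positively curved metrics with this property were first constructed in \cite{CGS,LP}.

\end{document}
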